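\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Arbitrarily fast blowup at infinity for the critical wave equation on compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing quintic wave equation on an arbitrary closed Riemannian three-manifold. Given any increasing function of time, we construct global solutions which are bounded in the energy space, tend weakly to zero, and whose $H^s$ norms, $s>1$, are not bounded by that function. On flat tori and on the round sphere the norms exceed it at all large times. The solutions can be chosen with any finite degree of regularity. For every potential term we also construct $C^\infty$ solutions whose norms grow exactly exponentially. All these solutions consist of two ground states which follow geodesics forever and concentrate at a logarithmic rate comparable to the inverse of their distance.
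\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension three, and let $h\in C^\infty(M)$ be real. This paper is about real solutions of the energy critical wave equation
\begin{equation}\label{eq:main}
(\partial_t^2-\Delta_g+h)u=u^5 .
\end{equation}
At small scales the equation is modeled on its Euclidean version, which has the static solutions
\[ W(y)=(1+\tfrac13|y|^2)^{-\frac12},\qquad W_\lambda(y)=\lambda^{-\frac12}W(y/\lambda). \]
For an integer $k\geq2$, we call a solution a \emph{cascade of order $k$} if $(u,\partial_tu)\in C([0,\infty);H^k\times H^{k-1})$ is bounded in $H^1\times L^2$, tends weakly to zero in that space as $t\to\infty$, and $\|u(t)\|_{H^s}\to\infty$ for every $s\in(1,k]$. Our main result says that cascades exist on every $M$ and that there is no limit to their speed.

\begin{theorem}\label{thm:fast}
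Let $h=0$, let $k\geq2$, and let $\Theta:[0,\infty)\to[1,\infty)$ be any increasing function. Then Eq.~\eqref{eq:main} has a cascade $u$ of order $k$ with
\begin{equation}\label{eq:fast}
\limsup_{t\to\infty}\frac{\|u(t)\|_{H^s(M)}}{\Theta(t)}=\infty\qquad\text{for all }s\in(1,k].
\end{equation}
If $M$ contains two geometrically distinct closed geodesics with a common point, in particular if $M$ is a flat torus or the round sphere, then $u$ can be chosen so that $\limsup$ may be replaced by $\lim$. The same statements hold for $h=\frac18\mathrm{Scal}_g$, and for every constant $h$ if $M$ is a flat torus.
\end{theorem}

Exponential growth can be achieved with smooth solutions and without any condition on $h$.

\begin{theorem}\label{thm:smooth}
For all $(M,g,h)$ there is $\kappa_0>0$ such that for each $\kappa\geq\kappa_0$, Eq.~\eqref{eq:main} has a solution $u\in C^\infty([0,\infty)\times M)$ which is a cascade of every order and satisfies
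\[ \|u(t)\|_{H^s(M)}\simeq e^{2\kappa(s-1)t}\qquad\text{for all }s\geq1,\ t\geq0 . \]
\end{theorem}

We place these statements among the known results, beginning with $\R^3$ and $h=0$. Krieger, Schlag and Tataru \cite{KST} constructed solutions which concentrate a ground state in finite time, and Nahas and Shahshahani \cite{NS} did so on curved backgrounds. Concentration in infinite time was discovered by Donninger and Krieger \cite{DK}, whose paper is our starting point. They obtained radial energy class solutions with scale $\lambda(t)=t^{-\nu}$ for small $|\nu|$. They expected these solutions to be smooth, part of the restriction on $\nu$ to be technical, and the method to extend to other critical problems. Pillai \cite{Pillai} realized a larger class of scales, including oscillating ones. Radial global solutions resolve into a free wave and ground states by Duyckaerts, Kenig and Merle \cite{DKM}, and at most one ground state occurs by R.~Shen \cite{Shen}. Without symmetry, Kadar \cite{Kadar1,Kadar2} constructed multi-solitons and solutions in which several solitons collapse at one point in finite time. Chen, Holmer and S.~Shen \cite{CHS} found a global tower of sign-changing bubbles with inner scale $t^{-4}$. In dimensions $4$, $5$ and $6$ the interaction of ground states produces the scales $e^{-ct^{2/3}}$, $t^{-2}$ and $e^{-ct}$, respectively \cite{GJZ,JM,Jen}.

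On a compact manifold, blowup at infinity is an instance of a question of Bourgain \cite{Bou00}: can the higher Sobolev norms of a global solution of a Hamiltonian equation be unbounded, and how fast can they grow? For the cubic Schr\"odinger equation on $\mathbb T^2$ the growth is at most polynomial \cite{Bou96}. Large finite growth was proved in \cite{CKSTT}, unbounded orbits were recently constructed by X.~Chen \cite{Chen1}, and a counterexample to subpolynomial growth is announced in \cite{Note}. Unbounded orbits are also known for the cubic Szeg\H o equation \cite{GG} and the half-wave equation \cite{Chen2}. Kehle and Moschidis \cite{KM} obtained growth over finite time intervals for a nonlinear wave equation on Schwarzschild--AdS. We are not aware of an earlier cascade for Eq.~\eqref{eq:main} on any compact manifold. In contrast to the defocusing examples, our solutions are large and rely on the focusing sign.

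The mechanism is as follows. For $|y|\gg\lambda$ we have $W_\lambda\approx q/|y|$ with the \emph{charge} $q=\sqrt{3\lambda}$, and this expansion has no constant term. Away from two small bubbles, $u$ should therefore be a linear wave of the form $q_j/r_j+o(1)$ near the $j$-th center, where $r_j$ is the distance to it. This is the boundary condition of a resonant point interaction \cite{AGHH}. For $p_1\neq p_2$ let $E(p_1,p_2)$ be the least $E$ for which
\begin{equation}\label{eq:E}
(-\Delta_g+h)\phi=E\phi\ \text{ on }M\setminus\{p_1,p_2\},\qquad \phi=\frac{q_j}{\dist(\cdot,p_j)}+o(1)\ \text{ at }p_j,
\end{equation}
has a nonzero solution for some $q_1,q_2\in\R$. If $E=-\kappa^2<0$, the charges can decay like $e^{-\kappa t}$, and $\kappa\simeq1/\dist(p_1,p_2)$ when the points are close. A related condition on a Green's function fixes the rate of blowup at infinity for the critical heat equation in a three-dimensional domain \cite{GK,AdP}. Theorems \ref{thm:fast} and \ref{thm:smooth} are deduced from the following result, which justifies this picture for moving points.

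\begin{theorem}\label{thm:geo}
Let $\mc K\subset M\times M$ be closed, with $E<0$ on $\mc K$ off the diagonal. For each $k\geq2$ there is $v_k>0$ with the following property. Let $x_1,x_2$ be geodesics of constant speeds in $[0,v_k]$ such that $(x_1(t),x_2(t))\in\mc K$ and $d(t):=\dist(x_1(t),x_2(t))>0$ for large $t$. Then there are $t_0$, a positive function $\lambda$, and a solution $u$ such that $u(t_0+\cdot)$ is a cascade of order $k$ and, for large $t$,
\begin{equation}\label{eq:law}
\|u(t)\|_{H^s}\simeq\lambda(t)^{1-s}\quad(1\leq s\leq k),\qquad \log\frac1{\lambda(t)}\simeq\int_{t_0}^t\frac{dt'}{d(t')} .
\end{equation}
The constants in the second relation depend only on $M,g,h,\mc K$. If both geodesics are constant, then $u$ can be taken smooth, the first relation holds for all $s\geq1$, and $\lambda(t)=ce^{-2\kappa t}$ with $\kappa^2=-E(x_1,x_2)$.
\end{theorem}

No lower bound on $d$ is assumed. A near collision at distance $b$ shrinks $\lambda$ by a large power of $b$, and Theorem \ref{thm:fast} results from arranging infinitely many extremely close encounters. We do not know whether Theorem \ref{thm:fast} holds with $C^\infty$ solutions.

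\subsection{A roadmap of the proof}
\begin{enumerate}
\item In Section \ref{sec:lin} we solve the linear wave equation with two moving point interactions. Division by a singular weight turns it into an ordinary wave equation on a weighted manifold. An adiabatic argument, uniform through the near collisions, gives a decaying solution with positive charges.
\item In Section \ref{sec:app} we replace the singularities by ground states and correct the result alternately at the centers and away from them. This scheme goes back to \cite{KST,DK}; for versions along timelike curves see \cite{Kadar1,Hintz}, and \cite{Stuart} for geodesic motion of solitons over finite times. The error becomes smaller than any given power of $\lambda$.
\item In Section \ref{sec:energy} we invert the linearized operator. The multiplier dilates together with the bubbles, as in the energy-virial functionals of \cite{RR,Jen}. We use a degenerate energy which requires no orthogonality conditions for the zero modes. Section \ref{sec:exact} then produces an exact solution by contraction.
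\item In Section \ref{sec:geo} we verify the condition $E<0$ and select the geodesics.
\end{enumerate}

\subsection{Notation}
We write $a\lesssim b$ for $a\leq Cb$, and $a\simeq b$ if also $b\lesssim a$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. On $\R\times M$ we put $G=-dt^2+g$ and $P=-\Box_G+h=\partial_t^2-\Delta_g+h$. Spacetime derivatives are measured with $dt^2+g$.

Sections \ref{sec:lin}--\ref{sec:exact} treat all pairs of geodesics as in Theorem \ref{thm:geo} at once, and $v$ is the larger of the two speeds. \emph{An estimate involving $i$ derivatives, including their existence, is asserted for $v$ below a threshold depending on $i$ and for sufficiently large times.} Unless stated otherwise, the threshold and the constants depend only on $M,g,h,\mc K,i$ and on the stage of the construction. The initial time may also depend on the geodesics. For $v>0$ only finitely many derivatives and stages are used in the end.

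We use two classical facts about $L=-\Delta-5W^4$ on $\R^3$, see \cite{Rey,BE}. It has exactly one negative eigenvalue $-\nu^2$, which is simple, with a smooth, exponentially decaying, $L^2$-normalized eigenfunction $Y$. Its kernel in $\dot H^1$ is spanned by $\partial_1W,\partial_2W,\partial_3W$ and $\frac12W+y\cdot\nabla W$.

\section{The linear equation with two point interactions}\label{sec:lin}

\subsection{Change of variables}
Fix a smooth positive function $\ell(p_1,p_2)$ off the diagonal of $M\times M$ which is a constant multiple of the distance near the diagonal, and such that $100\ell$ is less than the distance, the injectivity radius, and $1$. Then $\ell(t):=\ell(x_1(t),x_2(t))$ satisfies
\begin{equation}\label{eq:ell}
\ell\simeq d,\qquad |\ell^{(i)}|\lesssim v\ell^{1-i}\quad(i\geq1).
\end{equation}
The world line $t\mapsto(t,x_j(t))$ is a timelike geodesic with proper time $\tau=c_jt$, where $c_j=(1-|\dot x_j|^2)^{1/2}$. Let $(\tau,y)$ be Fermi coordinates around it and $r_j=|y|$. In these coordinates $G$ is the Minkowski metric up to $O(r_j^2)$. Since $G$ is a product, $t-\tau/c_j$ is linear in $y$ with coefficients $O(v)$. Hence the time function
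\[ T=t+\sum_j\chi\Big(\frac{r_j}{4\ell(t)}\Big)\Big(\frac{\tau}{c_j}-t\Big) \]
satisfies $|\nabla^i(T-t)|\lesssim v\ell^{1-i}$ for $i\geq0$. From now on $\ell$ means $\ell(T)$, and $T=\tau/c_j$ for $r_j\leq3\ell$.

The $j$-th \emph{tube} is the set $\{r_j\leq\ell\}$. Put $r=r_j$ there and $r=\ell$ outside the tubes. For a positive function $m$ we write $f=O_r(m)$ if, for all $i$ and $\alpha$,
\[ |(\ell\partial_\tau)^i\,r^{|\alpha|}\partial_y^\alpha f|\lesssim m\ \text{ in the tubes for }r>0,\qquad |\ell^i\nabla^if|\lesssim m\ \text{ elsewhere}. \]
An operator has \emph{size} $m$ if it is a polynomial of degree at most two in $\ell\partial_\tau$ and the fields $y^a\partial_b$ (in $\ell\nabla$ away from the world lines), with coefficients $c$ obeying $|\ell^i\nabla^ic|\lesssim m$ for all $i$. Such an operator maps $O_r(m')$ to $O_r(mm')$. Taylor's formula in $y$ gives
\begin{equation}\label{eq:P}
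P=-\Delta_y+\mc R\quad\text{for }r_j\leq3\ell,\qquad \mc R\text{ of size }\ell^{-2}.
\end{equation}

Let $\partial_T$ be the field normal to the level sets $\Sigma_T$ of $T$ with $\partial_TT=1$. It is tangent to the world lines. Its flow identifies the slices with one manifold $\Sigma$ with two fixed marked points $p_1,p_2$, and $G=-N^2dT^2+\gamma$, where $\gamma$ is the induced metric. Define
\[ \omega=\ell^{-1}+\sum_j\chi(r_j/\ell)(r_j^{-1}-\ell^{-1})\simeq r^{-1},\qquad V=\omega^{-1}P\omega\quad(r>0). \]

\begin{lemma}\label{lem:coef}
We have $|V|\lesssim\ell^{-2}$, and $V=h+O(v\ell^{-2})$ outside the sets $r_j\leq2\ell$. For $i\geq1$,
\[ |\partial_T^i\log N|+|\partial_T^i\gamma|_\gamma+|\partial_T^i\log\omega|+\ell^2|\partial_T^iV|\lesssim v\ell^{-i}. \]
\end{lemma}

\begin{proof}
Up to time translation, the Fermi chart depends on $\tau$ only through its frame, which moves with speed $O(v)$ in a compact set. So the coefficients of $G$ and $P$ in this chart are bounded with all derivatives, and their $\tau$-derivatives are $O(v)$. The coefficients $G_{0a}=O(r^2)$ vanish identically for $v=0$. Thus in a tube $\partial_T-c_j\partial_\tau$ is a combination of the fields $y^ay^b\partial_c$ with smooth coefficients $O(v)$. As $\omega=r^{-1}$ and $V=r\mc R(r^{-1})$ there, the claims follow in the tubes. Outside them $\partial_T-\partial_t$, $\log N$ and $\ell\partial_t\log\omega$ are $O_r(v)$, and $\partial_t$ is a Killing field commuting with $P$. This gives the remaining claims.
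\end{proof}

\subsection{The weighted formulation}
Put
\[ (\psi,\zeta)=\int_\Sigma\psi\zeta\,\omega^2N^{-1}d\mathrm{vol}_\gamma,\qquad
\fa(\psi,\zeta)=\int_\Sigma\big(\gamma(\nabla\psi,\nabla\zeta)+V\psi\zeta\big)\omega^2N\,d\mathrm{vol}_\gamma, \]
$\|\psi\|^2=(\psi,\psi)$, and $\|\psi\|_1^2=\|\nabla\psi\|^2+\ell^{-2}\|\psi\|^2$. The completion $\mc H$ of $C^\infty(\Sigma)$ in $\|\cdot\|_1$ does not depend on $T$. In polar coordinates at $p_j$ the measure is comparable to $dr\,d\sigma$. The Sobolev inequality in the variable $r$ therefore gives
\begin{equation}\label{eq:trace}
\sup_{0<r<2\ell}\int_{S^2}|\psi(r\sigma)|^2d\sigma\lesssim\ell\|\psi\|_1^2 .
\end{equation}
Consequently $\psi\mapsto\psi(p_j)$ extends continuously to $\mc H$, and the embedding of $\mc H$ into the weighted $L^2$ space is compact. By Lemma \ref{lem:coef}, the $i$-th time derivatives of the two forms are bounded by $Cv\ell^{-i}\|\psi\|\|\zeta\|$ and $Cv\ell^{-i}\|\psi\|_1\|\zeta\|_1$.

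We say that $\phi=\omega\psi$ solves $P\phi=f$ \emph{with point interactions} if
\begin{equation}\label{eq:weak}
\tfrac{d}{dT}(\psi',\zeta)+\fa(\psi,\zeta)=(F,\zeta)\quad\text{for all }\zeta\in\mc H,\qquad F=N^2f/\omega,
\end{equation}
where $'=\partial_T$. This implies $P\phi=f$ for $r>0$. The \emph{charges} of $\phi$ are $q_j(T)=\psi(T,p_j)$.

\begin{lemma}\label{lem:reg}
Let $m(T)>0$ vary by a bounded factor on intervals of length $\ell$. Suppose that Eq.~\eqref{eq:weak} holds, that $f=O_r(m/(\ell r))$, and that $\|\partial_T^i\psi\|_1\lesssim m\ell^{\frac12-i}$ for all $i$. Then for every $b\in(0,1)$
\begin{equation}\label{eq:reg}
\phi=O_r(m\ell/r),\qquad q_j=O_r(m\ell),\qquad \phi-q_j/r=O_r\big(m(r/\ell)^b\big)\ \text{ in the $j$-th tube}.
\end{equation}
If $f=0$ one can take $b=1$.
\end{lemma}

\begin{proof}
Consider the ball of radius $r/2$ around any point of a slice with $r>0$. By Eq.~\eqref{eq:trace} and the definition of $\|\cdot\|_1$, the quadratic mean of $\partial_T^i\psi$ over this ball is $O(m\ell^{1-i})$. The equation $P\phi=f$ is elliptic on the slice if $\partial_T\phi$ and $\partial_T^2\phi$ are moved to the right. Differentiation in $T$ adds second order spatial operators acting on fewer time derivatives. Interior estimates and induction give $\phi=O_r(m\ell/r)$.

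By Eq.~\eqref{eq:P}, $\Delta_y\phi=O_r(m/(\ell r))$ for $0<r_j<2\ell$. The Newton potential of this function is H\"older continuous of each order $b<1$. Its difference from $\phi$ is harmonic in the punctured ball and $O(m\ell/r)$. Hence $\phi=q_j/r+c+O(m(r/\ell)^b)$ for some $c=c(T)$. The same argument applies to the $\tau$-derivatives, and interior estimates control the $y$-derivatives of the remainder. Insert $\zeta=\chi(r_j/\delta)$ into Eq.~\eqref{eq:weak} at a fixed time. As $\delta\to0$ the gradient term tends to $-4\pi cN(p_j)$ and all other terms tend to zero. So $c=0$.

If $f=0$, we now know that $\Delta_y(\phi-q_j/r)=\mc R(q_j/r)+O_r(m\ell^{-2})$. Freezing the coefficients of $\mc R$ at $y=0$, we find $\mc R(q_j/r)=r^{-1}A(\tau,y/r)+O_r(m\ell^{-2})$. The function $A=O_r(m/\ell)$ is \emph{even} on $S^2$ because the fields $y^a\partial_b$ preserve parity. Thus $(\Delta_{S^2}+2)B=A$ has a unique even solution, and $\Delta_y(rB)=r^{-1}A$. The remainder $\phi-q_j/r-rB$ vanishes at $y=0$ and has Laplacian $O_r(m\ell^{-2})$, so it is $O_r(mr/\ell)$.
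\end{proof}

For constant geodesics $p_1,p_2$ we have $T=t$, $N=1$, $\gamma=g$, and we call $\fa$ the \emph{static form}. The preceding proof shows that its eigenfunctions give solutions of Eq.~\eqref{eq:E}. Conversely, let $\phi=\omega\psi$ solve an equation $(-\Delta_g+h)\phi=E\phi$ off the two points with $\phi=q_j/r_j+b_j+o(1)$. The same proof shows that this expansion may be differentiated. So $\psi$ is Lipschitz, and integration by parts gives
\begin{equation}\label{eq:green}
\fa(\psi,\psi)=E\|\psi\|^2-4\pi\sum_jq_jb_j .
\end{equation}
It follows that $E(p_1,p_2)$ is the lowest eigenvalue of the static form.

\subsection{Spectral theory}

\begin{lemma}\label{lem:spec}
There is $\vartheta\in[\frac12,1)$ such that for small $v$ the following holds. The lowest eigenvalue of $\fa$ relative to $(\cdot,\cdot)$ is simple and equals $-\kappa(T)^2$ with $\kappa\simeq\ell^{-1}$. All other eigenvalues are at least $-\vartheta^2\kappa^2$. The normalized positive eigenfunction $\Psi$ satisfies
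\[ \Psi(p_j)\simeq\ell^{-\frac12},\qquad |\kappa'|/\kappa+\|\Psi'\|\lesssim v\kappa . \]
Moreover, for arbitrary $h$, the function $E$ is continuous off the diagonal and tends to $-\infty$ at the diagonal.
\end{lemma}

\begin{proof}
We argue by compactness. Take any sequence of pairs of geodesics with $v\to0$ and any sequence of times. We may assume that the positions converge to a pair in $\mc K$. Project the slices to $M$. If the limit points are distinct, the limit problem is the static form of that pair, and its infimum is negative by assumption. If they coincide, dilate normal coordinates by $\ell^{-1}$. The limit problem is then the static form on $\R^3$ with $h=0$, $\ell=1$, and two points at a fixed distance $D$. Its infimum is also negative, since $\sum_je^{-\kappa r_j}/r_j$ is an eigenfunction when $\kappa D=e^{-\kappa D}$.

In both cases, match the marked points by diffeomorphisms tending to the identity. The metrics, the functions $N$ and the ratios of the weights then converge locally uniformly. The rescaled potentials converge boundedly almost everywhere. In the second case they tend to zero uniformly outside a fixed ball, by Lemma \ref{lem:coef}.

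Let $E_\infty<0$ be the infimum of the limit form. Compactly supported test functions show that the upper limit of the lowest rescaled eigenvalues is at most $E_\infty$. Normalized eigenfunctions with eigenvalues below a fixed negative number are bounded in the form norm. In the second case, testing their equation against themselves times the square of a cut-off shows that their mass outside a ball of radius $R$ is $O(R^{-2})+o(1)$. Hence subsequences converge to eigenfunctions of the limit form, strongly in weighted $L^2$ and weakly in the form norm. In particular the lowest eigenvalues tend to $E_\infty$, which is attained.

The modulus of a minimizer is a minimizer, and by the strong maximum principle it is positive off the marked points. So $E_\infty$ is simple, and the second eigenvalues cannot tend to $E_\infty$. Both charges of the positive minimizer are positive. Indeed, if $q_j=0$, then $\phi$ extends across $p_j$ as a smooth nonnegative solution vanishing at $p_j$, which the maximum principle forbids. Charges converge by Eq.~\eqref{eq:trace}. This proves the uniform statements on $\kappa$, the gap and $\Psi(p_j)$. The bounds on $\kappa'$ and $\Psi'$ follow by differentiating the eigenvalue equation and using the gap. Finally, the argument applied to static forms proves the last sentence; negativity is not needed for convergence in the first case, since $M$ is compact.
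\end{proof}

\subsection{Decaying solutions}

\begin{proposition}\label{prop:lin}
\begin{enumerate}
\item There is a solution $\phi_0$ of $P\phi_0=0$ with point interactions whose charges $q_1^0,q_2^0$ are positive and comparable. The function $q:=q_1^0$ satisfies
\begin{equation}\label{eq:decay}
\exp\Big(-\tfrac{11}{10}\int_T^{T'}\kappa\Big)\lesssim\frac{q(T')}{q(T)}\lesssim\exp\Big(-\tfrac9{10}\int_T^{T'}\kappa\Big),\qquad T\leq T',
\end{equation}
and Eq.~\eqref{eq:reg} holds with $m=q/\ell$ and $b=1$.
\item Let $m=q^\sigma\ell^{\sigma'}$ with $\sigma\geq2$, $\sigma'\in\R$, and let $f=O_r(m/(\ell r))$. Then $P\phi=f$ has a solution with point interactions which satisfies Eq.~\eqref{eq:reg} for all $b<1$, with $m\ell^{-3/2}$ in place of $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first consider sources $F$ which vanish for large $T$, and solutions which vanish for large $T$. These exist and are as regular in $T$ as $F$ is. This follows from Galerkin's method and the energy identities in Step 2.

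\emph{Step 1: the growth rate.} Let $\fn^2=\|\psi'\|^2+\|\psi\|_1^2$, $\xi=(\psi,\Psi)$, $\eta=(\psi',\Psi)$, and let $\perp$ denote the projection orthogonal to $\Psi$. Eq.~\eqref{eq:weak} gives
\[ \xi'=\eta+O(v\fn),\qquad\eta'=\kappa^2\xi+(F,\Psi)+O(v\kappa\fn). \]
Thus $z=\kappa\xi-\eta$ and $\tilde z=\kappa\xi+\eta$ obey
\begin{equation}\label{eq:z}
z'=-\kappa z-(F,\Psi)+O(v\kappa\fn),\qquad\tilde z'=\kappa\tilde z+(F,\Psi)+O(v\kappa\fn).
\end{equation}
Put
\begin{align*}
E^\perp&=\|(\psi')^\perp\|^2+\fa(\psi^\perp,\psi^\perp)+2\vartheta^2\kappa^2\|\psi^\perp\|^2\\
&=\|\psi'\|^2+\fa(\psi,\psi)-\eta^2+\kappa^2\xi^2+2\vartheta^2\kappa^2(\|\psi\|^2-\xi^2).
\end{align*}
The first line shows that $E^\perp\geq\|(\psi')^\perp\|^2+\vartheta^2\kappa^2\|\psi^\perp\|^2$ and that $E^\perp\gtrsim\|\psi^\perp\|_1^2$. The second gives
\[ (E^\perp)'=4\vartheta^2\kappa^2(\psi^\perp,(\psi')^\perp)+2(F,(\psi')^\perp)+O(v\kappa\fn^2). \]
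With $B=\tilde z^2+E^\perp$ we obtain $z^2+B\simeq\fn^2$ and
\begin{equation}\label{eq:B}
B'\geq-2\vartheta\kappa B-Cv\kappa\fn^2-C\|F\|\fn .
\end{equation}
Eqs.~\eqref{eq:z} and \eqref{eq:B} imply
\begin{equation}\label{eq:duh}
\fn(T)\lesssim\int_T^\infty\exp\Big((1+Cv)\int_T^{T'}\kappa\Big)\|F(T')\|\,dT'.
\end{equation}

\emph{Step 2: higher derivatives.} Let $\psi_i=\partial_T^i\psi$ and $\fn_i^2=\|\psi_{i+1}\|^2+\|\psi_i\|_1^2$. Suppose that $\fn\lesssim w$ and $\|\partial_T^iF\|\lesssim w\ell^{-i-1}$ for all $i$, where $w(T')\lesssim w(T)\exp(-\frac12\int_T^{T'}\kappa)$ for $T\leq T'$. We claim that $\fn_i\lesssim w\ell^{-i}$.

Assume this for indices below $i$. Differentiating Eq.~\eqref{eq:weak} gives
\[ (\psi_i'',\zeta)+\fa(\psi_i,\zeta)+\sum_{n=1}^i\tbinom in\fa^{(n)}(\psi_{i-n},\zeta)=(F_i,\zeta),\qquad\|F_i\|\lesssim\ell^{-1}(v\fn_i+w\ell^{-i}). \]
For a large fixed $K$ define
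\[ E_i=\|\psi_{i+1}\|^2+\fa(\psi_i,\psi_i)+K\ell^{-2}\|\psi_i\|^2+2\sum_{n=1}^i\tbinom in\fa^{(n)}(\psi_{i-n},\psi_i). \]
Then $\fn_i^2\leq CE_i+C'w^2\ell^{-2i}$. In $E_i'$ the terms $\fa^{(n)}(\psi_{i-n},\psi_{i+1})$ cancel. Since $\|\psi_i\|\leq\fn_{i-1}$, we get $|E_i'|\lesssim\ell^{-1}(v\fn_i^2+\fn_iw\ell^{-i})$. For small $v$ this yields $-E_i'\leq\frac12\kappa E_i+Cw^2\ell^{-2i-1}$. Gronwall's inequality and Eq.~\eqref{eq:ell} prove the claim.

\emph{Step 3: proof of (1).} Let $T_n\to\infty$ and $F=\theta_n(T)\Psi(T_n)$. Here $\theta_n\geq0$ is a rescaled bump function of integral one, supported in $[T_n-\delta\ell(T_n),T_n]$. On this interval $\fn\lesssim1$ by Eq.~\eqref{eq:duh}. For small fixed $\delta$, Eq.~\eqref{eq:z} gives $z\geq\frac12$ at its left endpoint. So $B/z^2\leq C_*$ there, with a uniform $C_*$. At earlier times, as long as $B/z^2\leq2C_*$,
\[ z'/z=-(1+O(v))\kappa,\qquad(B/z^2)'\geq2(1-\vartheta)\kappa B/z^2-Cv\kappa . \]
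For small $v$ the bound $B/z^2\leq C_*$ therefore persists backward in time. Divide the solution by the value of $z$ at a fixed time and let $n\to\infty$, using Step 2 with $w=z$ for compactness. The limit solves the homogeneous equation and satisfies
\[ z>0,\qquad z'/z=-(1+O(v))\kappa,\qquad B\lesssim vz^2,\qquad\fn_i\lesssim z\ell^{-i}. \]
By Eq.~\eqref{eq:trace} and Lemma \ref{lem:spec} its charges are
\[ \frac{z+\tilde z}{2\kappa}\Psi(p_j)+\psi^\perp(p_j)\simeq\ell^{\frac12}z . \]
This gives Eq.~\eqref{eq:decay}, and Lemma \ref{lem:reg} completes the proof of (1).

\emph{Step 4: proof of (2).} The slices have bounded volume, so $\|\partial_T^iF\|\lesssim m\ell^{-2-i}$. Cut $F$ off smoothly on an interval of length $\ell(T_n)$ near $T_n$. Since $\sigma\geq2$, Eqs.~\eqref{eq:duh} and \eqref{eq:decay} give $\fn\lesssim m/\ell$, and Step 2 gives $\fn_i\lesssim m\ell^{-1-i}$. Let $T_n\to\infty$ and apply Lemma \ref{lem:reg}.
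\end{proof}

For $v=0$ we simply take $\phi_0=e^{-\kappa t}\omega\Psi$. In general we put
\[ \lambda=q^2/3,\qquad\mu=\lambda/\ell,\qquad\rho=r+\lambda, \]
and define $O_\rho(m)$ like $O_r(m)$, with $\rho$ in place of $r$ and with the world lines included. By Eqs.~\eqref{eq:ell} and \eqref{eq:decay}, $\lambda$ and $\mu$ decay at least exponentially and vary by bounded factors on intervals of length $\ell$. Furthermore $\log(1/\ell)\leq Cv\log(1/\lambda)+O(1)$. So for each $\delta>0$,
\begin{equation}\label{eq:tame}
\ell^{-1}\leq\mu^{-\delta}\qquad\text{for small $v$ and large $T$.}
\end{equation}

\section{Construction of an approximate solution}\label{sec:app}

\subsection{Accelerated world lines}
The bubbles exert a small force on each other, so their centers deviate from geodesics. We keep our coordinates and pull back the equation instead.

\begin{lemma}\label{lem:acc}
Let $a=(a_1,a_2)$, where $a_j(\tau)\in\R^3$ and $a_j=O_r(\mu/\ell)$. For large times there is a diffeomorphism $\Phi_a$, with $\Phi_0=\mathrm{id}$, such that in the $j$-th tube $G_a=\Phi_a^*G$ and $P_a=\Phi_a^*P$ have the form
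\begin{equation}\label{eq:fermi}
G_a=-(1+2a_j\cdot y)d\tau^2+dy^2+O(r^2),\qquad P_a=-\Delta_y-a_j\cdot\nabla_y+\mc R_a,
\end{equation}
with $\mc R_a$ of size $\ell^{-2}$. If $\tilde a$ is another such pair and $a-\tilde a=O_r(\mu^p/\ell)$ with $p\geq1$, then $|\nabla^i(\Phi_a-\Phi_{\tilde a})|\lesssim\mu^p\ell^{1-i}$. In that case $\mc R_a-\mc R_{\tilde a}$ in the tubes, and $P_a-P_{\tilde a}$ for $r\geq\ell/2$, have size $\mu^p\ell^{-2}$.
\end{lemma}

\begin{proof}
We seek a curve $\Gamma(\tau)$ and a frame $E_0=\Gamma',E_1,E_2,E_3$ with $\nabla_\tau E_0=a_j^bE_b$ and $\nabla_\tau E_b=a_j^bE_0$. In the Fermi chart of the geodesic write $\Gamma=(\tau,0)+\xi$ and $E_\alpha=\partial_\alpha+\zeta_\alpha$. The Christoffel symbols vanish on the axis, and those with a lower index $0$ vanish everywhere when $v=0$. The system thus reads
\[ \xi'=\zeta_0,\qquad\zeta'=O(|a_j|+v|\xi|+|\xi||\zeta|), \]
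with a smooth right-hand side obeying the corresponding Lipschitz bounds. Since $\int_\tau^\infty\mu^p\ell^{-1}\lesssim\mu^p$, integration from infinity is a contraction on a ball in the norm $\sup|\zeta|/\mu$. We obtain $|\zeta|\lesssim\mu$ and $|\xi|\lesssim\mu\ell$. Comparing the iterates for $a$ and $\tilde a$ in the norm $\sup|\zeta|/\mu^p$ gives the bounds $\mu^p$ and $\mu^p\ell$ for the differences. By the equations, each $\tau$-derivative costs a factor $\ell^{-1}$. The frame is orthonormal, because its Gram matrix and the Minkowski matrix solve the same linear system with integrable coefficients and have the same limit.

The map $(\tau,y)\mapsto\exp_{\Gamma(\tau)}(y^bE_b)$ differs from the identity by a smooth function of $(\tau,y,\xi,\zeta)$ which is $O(|\xi|+|y||\zeta|)$. Multiply this difference by $\chi(r_j/\ell)$ to define $\Phi_a$. In the tube, $G_a$ is the metric in Fermi coordinates of a curve with acceleration $a_j$, which has the standard form \eqref{eq:fermi}, see \cite[\S13.6]{MTW}. The statements on the operators follow from the bounds on $\Phi_a$ by Taylor's formula in $y$.
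\end{proof}

\subsection{The first approximation}
Put $\chi_j=\chi(2r_j/\ell)$ and $\chi_\lambda=\chi(r/\lambda)$. Given positive functions $q_j(T)$ we write
\[ \lambda_j=q_j^2/3,\qquad W_j=W_{\lambda_j}(y)=q_j(r_j^2+q_j^4/3)^{-\frac12}. \]

\begin{definition}
A triple $((q_j),a,U)$ is \emph{admissible} if
\begin{equation}\label{eq:adm}
q_j=q_j^0+O_r(q\mu^{\frac12}),\qquad a=O_r(\mu/\ell),\qquad U=\sum_j\chi_jW_j+w,\quad w=O_\rho(q\rho\ell^{-2}).
\end{equation}
Its \emph{error} is $e=P_aU-U^5$.
\end{definition}

We measure errors with the weights $m_p=\mu^pq/\ell$. In the tubes $W_j=O_\rho(q/\rho)$, and hence
\begin{equation}\label{eq:prod}
W_j^4=O_\rho(\lambda^2\rho^{-4}),\qquad W_j^3w=O_\rho(\lambda^2\rho^{-2}\ell^{-2}).
\end{equation}
For $r\geq\lambda$ we also have $W_j-q_j/r=O_\rho(q\lambda^2\rho^{-3})$ and $\partial_{q_j}W_j-1/r=O_\rho(\lambda^2\rho^{-3})$.

\begin{lemma}\label{lem:first}
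There is an admissible triple with $e=O_\rho(m_1\rho^{-2})$.
\end{lemma}

\begin{proof}
Take $q_j=q_j^0$, $a=0$ and $w=(1-\chi_\lambda)(\phi_0-\sum_j\chi_jq_j/r_j)$. This is admissible because $b=1$ in Proposition \ref{prop:lin}(1). For $r\geq\ell/2$ we have $U=\phi_0+\sum_j\chi_j(W_j-q_j/r_j)$, so $e=O_\rho(q\lambda^2\ell^{-5})$. For $r_j\leq\ell/2$,
\[ e=\mc RW_j+Pw-\big[(W_j+w)^5-W_j^5\big]. \]
The bracket is $O_\rho(q\lambda^2\rho^{-3}\ell^{-2})$. For $r\leq2\lambda$ each of the first two terms obeys this bound. For $r\geq2\lambda$ their sum is $\mc R(W_j-q_j/r)$, which obeys it too. Finally $q\lambda^2\rho^{-3}\ell^{-2}\leq m_1\rho^{-2}$.
\end{proof}

\subsection{Improvement at the centers}
We need the following consequence of the Fredholm theory of the Laplacian \cite{McOwen,Bartnik}. Let $\theta\in(0,1)$, and consider $L$ as a map between the weighted Sobolev spaces of growth orders $\theta$ and $\theta-2$. It is Fredholm, and its range is the annihilator of the solutions of $Lf=0$ of order $-1-\theta$. These lie in $\dot H^1$. Since $\frac12W+y\cdot\nabla W$ decays exactly like $|y|^{-1}$, they are the combinations of the $\partial_bW$. Consequently, if $|\partial^\alpha F|\lesssim\langle y\rangle^{-2-|\alpha|}$ for all $\alpha$, there are $c\in\R^3$ and $f$, depending linearly on $F$, with
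\begin{equation}\label{eq:fred}
Lf-c\cdot\nabla W=F,\qquad|c|\lesssim1,\qquad|\partial^\alpha f|\lesssim\langle y\rangle^{\theta-|\alpha|}.
\end{equation}
Here $c$ makes $F+c\cdot\nabla W$ orthogonal to all $\partial_bW$, and the pointwise bounds come from interior estimates on dyadic annuli. Each bound involves finitely many derivatives of $F$.

\begin{lemma}\label{lem:inner}
Let an admissible triple have error $O_\rho(m_p\rho^{-2})$ with $p\geq1$. One can change $a$ by $O_r(\mu^p/\ell)$ and $w$ by $O_\rho(\mu^{p-1}q\rho\ell^{-2})$ so that the new error is $O_\rho(m_{p-1/8}/(\ell\rho))$.
\end{lemma}

\begin{proof}
Apply Eq.~\eqref{eq:fred} with $\theta=\frac18$ in the variable $y/\lambda_j$, for each $\tau$. This gives $w_j$ and $\hat a_j$ with
\[ (-\Delta_y-5W_j^4)w_j-\hat a_j\cdot\nabla_yW_j=-\chi_je,\qquad w_j=O_\rho\big(m_p(\rho/\lambda)^{\frac18}\big),\quad\hat a_j=O_r(m_p/q). \]
The time derivatives are controlled by linearity, since $\ell\partial_\tau$ at fixed $y/\lambda_j$ equals $\ell\partial_\tau+(\ell\partial_\tau\log\lambda_j)\,y\cdot\nabla_y$. Replace $a$ by $\tilde a=a+\hat a$ and $U$ by $U+\sum_j\chi_jw_j$. These changes have the stated sizes. For $r\geq\ell/2$ every term of the new error is $O_\rho(m_{p-1/8}\ell^{-2})$. For $r_j\leq\ell/2$ the new error equals
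\[ (\mc R_{\tilde a}-\tilde a_j\cdot\nabla_y)w_j-\hat a_j\cdot\nabla_yw+(\mc R_{\tilde a}-\mc R_a)U-\big[(U+w_j)^5-U^5-5W_j^4w_j\big]. \]
The third term is $O_\rho(m_p/(\ell\rho))$ by Lemma \ref{lem:acc}. The others are $O_\rho(m_{p-1/8}\ell^{-2})$, where Eq.~\eqref{eq:prod} is used for the last one.
\end{proof}

\subsection{Improvement away from the centers}

\begin{lemma}\label{lem:outer}
Let an admissible triple have error $O_\rho(m_p/(\ell\rho))$ with $p\geq\frac78$. One can change $q_j$ by $O_r(q\mu^{p-1/8})$ and $w$ by $O_\rho(\mu^{p-1/4}q\rho\ell^{-2})$ so that the new error is $O_\rho(m_{p+3/4}\rho^{-2})$.
\end{lemma}

\begin{proof}
Solve $P\phi=-e$ with point interactions by Proposition \ref{prop:lin}(2), and let $\hat q_j$ be the charges. By Eq.~\eqref{eq:tame}, the bounds \eqref{eq:reg} hold with $m=m_{p-1/8}$ and $b=\frac78$. Replace $q_j$ by $q_j+\hat q_j$, and let $\hat W_j=O_\rho(m\ell/\rho)$ be the resulting change of $W_j$. Add to $w$ the function
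\[ \hat w=(1-\chi_\lambda)\Big(\phi-\sum_j\chi_j\hat q_j/r_j\Big)=O_\rho\big(m(\rho/\ell)^{\frac78}\big). \]
These changes have the stated sizes. Put $\hat U=\sum_j\chi_j\hat W_j+\hat w$. We must show that the new error is $O_\rho(m\mu^{7/8}\rho^{-2})$.

By Lemma \ref{lem:acc}, $(P_a-P)\hat U=O_\rho(m\mu\rho^{-2})$. For $r\geq\ell/2$, both $e+P\hat U=\sum_jP[\chi_j(\hat W_j-\hat q_j/r_j)]$ and $(U+\hat U)^5-U^5$ are $O_\rho(m\mu^2\ell^{-2})$. For $r_j\leq\ell/2$ write $H(W,w)=(W+w)^5-W^5$. The rest of the new error is then
\[ \big[e+\mc R\hat W_j+P\hat w\big]-\big[H(W_j+\hat W_j,w+\hat w)-H(W_j,w)\big]. \]
For $r\leq2\lambda$ each term of the first bracket is $O_\rho(m\mu^{7/8}\lambda^{-2})$. For $r\geq2\lambda$ that bracket equals $\mc R(\hat W_j-\hat q_j/r)=O_\rho(m\lambda^2\ell^{-1}\rho^{-3})$. By Eq.~\eqref{eq:prod} the second bracket is
\[ O_\rho\big(m\lambda^2\ell^{-1}\rho^{-3}+m\lambda^2\rho^{-4}(\rho/\ell)^{\frac78}\big). \]
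As $\lambda\leq\rho$, all these bounds are $\lesssim m\mu^{7/8}\rho^{-2}$.
\end{proof}

\begin{proposition}\label{prop:app}
For every $\beta$ there is an admissible triple with $e=O_\rho(\lambda^\beta)$. The constants in Eq.~\eqref{eq:adm} can be taken independent of $\beta$. If $v=0$, there is one smooth triple which works for all $\beta$.
\end{proposition}

\begin{proof}
Start from Lemma \ref{lem:first} and apply Lemmas \ref{lem:inner} and \ref{lem:outer} alternately. Each round raises $p$ by $\frac58$, and $\mu\leq\lambda^{1/2}$ by Eq.~\eqref{eq:tame}. This proves the first claim. After the first use of Lemma \ref{lem:inner}, every change is smaller than the corresponding bound in Eq.~\eqref{eq:adm} by a positive power of $\mu$. This proves the second claim, since the initial time may depend on $\beta$.

If $v=0$, all increments of $q_j$, $a$ and $w$ are smooth, and their exponential decay rates tend to infinity. Sum them by Borel's method: multiply the $n$-th increments by $1-\chi(t/t_n)$, with $t_n\to\infty$ sufficiently fast. The resulting triple differs from the $n$-th one by $O_\rho(\lambda^{\beta_n})$ with $\beta_n\to\infty$. By Lemma \ref{lem:acc} the same is true of its error, up to a fixed power of $\lambda$.
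\end{proof}

\section{The linearized equation}\label{sec:energy}

Fix a triple from Proposition \ref{prop:app}. In this section we solve
\begin{equation}\label{eq:linz}
(P_a-5U^4)\eps=f
\end{equation}
for sources which decay like $\lambda^\beta$, $\beta\geq\beta_0$. It is essential that $\beta_0$ depends only on the constants in Eq.~\eqref{eq:adm}, and not on the order of the approximation.

\subsection{A degenerate coercivity estimate}

\begin{lemma}\label{lem:coer}
Let $0<\lambda\leq R$ and $f\in H^1(B_R)$, where $B_R\subset\R^3$ is the ball of radius $R$ around the origin. Put
\[ Q(f)=\int_{B_R}|\nabla f|^2-5W_\lambda^4f^2,\qquad Y_{\lambda,R}=\chi(2|y|/R)\lambda^{-\frac32}Y(y/\lambda),\qquad\alpha=\int fY_{\lambda,R}. \]
For a suitable absolute constant $C_1$, the form $Q^+(f)=Q(f)+C_1(R^{-2}\int_{B_R}f^2+\lambda^{-2}\alpha^2)$ satisfies
\[ |Q(f)|+\lambda^{-2}\alpha^2+R^{-2}\int_{B_R}\big((|y|+\lambda)^2|\nabla f|^2+f^2\big)\lesssim Q^+(f). \]
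\end{lemma}

\begin{proof}
By scaling let $R=1$. With $\eta_1=\cos(\pi|y|/2)$ and $\eta_2=\sin(\pi|y|/2)$ we have
\[ Q(f)=Q(\eta_1f)+Q(\eta_2f)-\tfrac{\pi^2}4\int f^2 . \]
The function $\eta_1f$ extends by zero to $H^1(\R^3)$. Hence
\[ Q(\eta_1f)\geq-\nu^2\lambda^{-2}\Big(\int\eta_1f\lambda^{-\frac32}Y(y/\lambda)\Big)^2\geq-C\lambda^{-2}\alpha^2-C\int f^2, \]
because $\eta_1-\chi(2|y|)=O(|y|^2)$. Since $|y|^2W_\lambda^4\lesssim1$ and $\eta_2\geq|y|$, we also have $Q(\eta_2f)\geq\frac12\int|y|^2|\nabla f|^2-C\int f^2$. This bounds all terms except $\lambda^2\int|\nabla f|^2$, and that term is at most $\lambda^2|Q(f)|+5\int f^2$.
\end{proof}

\subsection{The energy estimate}
Let $R=\delta\ell$ with a small constant $\delta$ fixed below, and let $B_j=\{r_j<R\}\subset\Sigma_T$. Denote by $Q_j,Q_j^+,Y_j,\alpha_j$ the objects of Lemma \ref{lem:coer} for the function $\eps(T)$ on $B_j$ and the scale $\lambda_j$. Put
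\[ \|\eps\|_E^2=\sum_j\Big(Q_j^++\int_{B_j}\eps_\tau^2\Big)+\int_{\Sigma_T\setminus(B_1\cup B_2)}|\nabla\eps|^2+\ell^{-2}\eps^2, \]
where the last gradient includes the time derivative.

\begin{lemma}\label{lem:energy}
There is a quadratic functional $\mc E(T)$ such that every finite energy solution of Eq.~\eqref{eq:linz} satisfies
\begin{gather}
|\mc E|\lesssim\|\eps\|_E^2\leq C\mc E+C'\sum_j\lambda^{-2}\alpha_j^2,\qquad|\mc E'|\lesssim\ell^{-1}\big(\|\eps\|_E^2+\|f\|_{L^\infty(\Sigma_T)}^2\big),\label{eq:en}\\
|\partial_\tau^2\alpha_j-\nu^2\lambda_j^{-2}\alpha_j|\lesssim\ell^{-1}\big(\|\eps\|_E+\|f\|_{L^\infty(\Sigma_T)}\big).\label{eq:alpha}
\end{gather}
\end{lemma}

\begin{proof}
In this proof $\partial_T$, the future unit normal $n$ and all volume forms refer to $G_a$. Let $b_j=\partial_\tau\log\lambda_j=O_r(\ell^{-1})$. With a large constant $K$ define
\[ X=\Big(1-\sum_j\chi(r_j/R)\Big)\partial_T+\sum_j\chi(r_j/R)\,c_j(\partial_\tau+b_j\,y\cdot\nabla_y),\qquad V_1=5\sum_j\chi_jW_j^4-K\ell^{-2}. \]
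By Eq.~\eqref{eq:prod}, Eq.~\eqref{eq:linz} reads $\Box_{G_a}\eps+V_1\eps=-f+O(\ell^{-2})\eps$. Put
\[ \mc L=G_a^{-1}(d\eps,d\eps)-V_1\eps^2,\qquad J=X\eps\,\mathrm{grad}\,\eps-\tfrac12\mc LX,\qquad\mc E=\int_{\Sigma_T}G_a(J,n). \]
Then $-\mc E'$ is the integral over $\Sigma_T$ of the lapse times
\begin{equation}\label{eq:div}
\dv J=(\Box_{G_a}\eps+V_1\eps)X\eps-\tfrac12\big[(\mathrm{Lie}_XG_a^{-1})(d\eps,d\eps)-(XV_1)\eps^2+\mc L\dv X\big].
\end{equation}

In $B_j$ the metric $G_a$ differs from the Minkowski metric by $O_\rho(\rho^2\ell^{-2})$, because $|a_j|\lesssim\lambda\ell^{-2}$. The density of $\mc E$ with respect to $dy$ is therefore
\[ \tfrac{c_j}2\big(\eps_\tau^2+|\nabla_y\eps|^2-5W_j^4\eps^2+K\ell^{-2}\eps^2\big)+O(\delta)\big(\eps_\tau^2+\rho^2R^{-2}|\nabla_y\eps|^2\big)+O(1+\delta^2K)\ell^{-2}\eps^2, \]
with constants independent of $\delta$ and $K$. Outside the balls $X=\partial_T+O(\delta)$ and $\chi_jW_j^4=o(\ell^{-2})$, so the density is comparable to $|\nabla\eps|^2+K\ell^{-2}\eps^2$. Fix $\delta$ small and then $K\gg\delta^{-2}$. Lemma \ref{lem:coer} gives the first part of Eq.~\eqref{eq:en}.

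Since $|X\eps|\lesssim|\eps_\tau|+r\ell^{-1}|\nabla_y\eps|$ in $B_j$, we have $\|X\eps\|_{L^2}\lesssim\|\eps\|_E$. This handles the first term of Eq.~\eqref{eq:div}. Outside the balls the bracket is $O(\ell^{-1})(|\nabla\eps|^2+\ell^{-2}\eps^2)$. In $B_j$ put $\mathfrak e=\eps_\tau^2+\rho^2\ell^{-2}|\nabla_y\eps|^2+\ell^{-2}\eps^2$. There we have
\begin{gather*}
XW_j^4=-2c_jb_jW_j^4,\qquad\dv X=3c_jb_j+O(\rho^2\ell^{-3}),\\
(\mathrm{Lie}_XG_a^{-1})(d\eps,d\eps)=-2c_jb_j|\nabla_y\eps|^2+O(\ell^{-1}\mathfrak e).
\end{gather*}
As $\rho^2W_j^4\lesssim1$, the bracket equals $c_jb_j(|\nabla_y\eps|^2-5W_j^4\eps^2)+O(\ell^{-1}\mathfrak e)$. The function $b_j$ is constant on $B_j$, and the volume density is constant up to $O(\rho^2\ell^{-2})$. So the integral of the bracket is bounded by $C\ell^{-1}(|Q_j|+\int_{B_j}\mathfrak e)\lesssim\ell^{-1}\|\eps\|_E^2$. This proves Eq.~\eqref{eq:en}.

For Eq.~\eqref{eq:alpha}, solve the equation in $B_j$ for $\eps_{\tau\tau}$:
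\[ \eps_{\tau\tau}=(\Delta_y+5W_j^4)\eps+O_\rho(\rho^2\ell^{-2})\nabla_y\nabla_{\tau,y}\eps+O_\rho(\rho\ell^{-2})\nabla_y\eps+O(\ell^{-1})\eps_\tau+O(\ell^{-2})\eps+O(1)f . \]
Integrate against $Y_j$ and move all $y$-derivatives off $\eps$. The result is $\nu^2\lambda_j^{-2}\alpha_j$ up to terms bounded by the right-hand side of Eq.~\eqref{eq:alpha}; derivatives of the cut-off in $Y_j$ come with a factor exponentially small in $R/\lambda$. The other terms of $\partial_\tau^2\alpha_j$ obey the same bound because $\|\partial_\tau^iY_j\|_{L^2}\lesssim\ell^{-i}$.
\end{proof}

\subsection{The unstable modes}
We treat Eq.~\eqref{eq:alpha} as a boundary value problem.

\begin{lemma}\label{lem:apriori}
There is $\beta_0$ such that the following holds for $\beta\geq\beta_0$, for $T_1$ large depending on $\beta$, and for $T_2\geq T_1+1$. Let $\eps$ solve Eq.~\eqref{eq:linz} on $[T_1,T_2]$ with
\begin{equation}\label{eq:final}
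\eps(T_2)=0,\qquad\eps_\tau(T_2)=\sigma_1Y_1+\sigma_2Y_2\quad\text{for some }\sigma_j\in\R .
\end{equation}
Then, with a constant depending on $\beta$,
\[ A:=\sup_{[T_1,T_2]}\lambda^{-\beta}\|\eps\|_E\lesssim D:=\sup\lambda^{-\beta}|f|+\sum_j(\ell\lambda^{-\beta-2}|\alpha_j|)(T_1). \]
\end{lemma}

\begin{proof}
The function $Z=\lambda^{\beta+2}/\ell$ satisfies $|\partial_\tau^2Z|\lesssim\ell^{-2}Z$. For large times this gives $(-\partial_\tau^2+\nu^2\lambda_j^{-2})Z\gtrsim\lambda^\beta/\ell$. Since $\alpha_j(T_2)=0$, Eq.~\eqref{eq:alpha} and the maximum principle yield $|\alpha_j|\lesssim Z(A+D)$, that is,
\begin{equation}\label{eq:gain}
\lambda^{-1}|\alpha_j|\lesssim\mu\lambda^\beta(A+D).
\end{equation}
On an interval of length $\lambda$ we have $|\partial_\tau\alpha_j|\lesssim\lambda^{-1}\sup|\alpha_j|+\lambda\sup|\partial_\tau^2\alpha_j|$. So $\partial_\tau\alpha_j(T_2)=\sigma_j\|Y_j\|_{L^2}^2$ is also bounded by the right-hand side of Eq.~\eqref{eq:gain}, and hence so is $\|\eps(T_2)\|_E$. Eq.~\eqref{eq:en} now gives
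\[ -\mc E'\leq C_0\ell^{-1}\mc E+C_\beta\ell^{-1}\lambda^{2\beta}(\mu^2A^2+D^2), \]
with $C_0$ independent of $\beta$. By Eq.~\eqref{eq:decay} we can fix $\beta_0$ so that $\lambda(T')^{2\beta_0}\lesssim\lambda(T)^{2\beta_0}\exp(-(C_0+1)\int_T^{T'}\ell^{-1})$. Gronwall's inequality and Eq.~\eqref{eq:en} then imply $A^2\lesssim(\sup_{T\geq T_1}\mu)^2A^2+D^2$. For large $T_1$ the first term is absorbed.
\end{proof}

\subsection{The solution operator}
We now carry $U$ and $e$ back to $\R\times M$ by $\Phi_a$ and keep their names, so that $PU-U^5=e$. The time function $T\circ\Phi_a^{-1}$ differs from $t$ by $O(\ell)$. We may therefore evaluate $\lambda$, $q$ and $\ell$ at $t$ in all bounds. Define
\[ \|f\|_{k,\beta}=\sup_{t\geq t_0}\lambda(t)^{-\beta}\|f(t)\|_{H^k(M)} \]
for continuous $H^k$-valued $f$. Increase $\beta_0$ so that $\lambda^{\beta_0}$ decays at a larger exponential rate than any solution of $P\eps=0$ can grow or decay. From here on, constants in estimates may depend on the geodesics and on the triple.

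\begin{proposition}\label{prop:S}
For large $t_0$ there is a linear operator $S$ with $(P-5U^4)Sf=f$ for $t\geq t_0$ and
\[ \|Sf\|_{k+1,\beta-C_k}+\|\partial_tSf\|_{k,\beta-C_k}\lesssim\|f\|_{k,\beta}\qquad(k\geq2,\ \beta\geq\beta_0+C_k). \]
Here $C_k$ depends only on $k$, and the implicit constant does not depend on $t_0$.
\end{proposition}

\begin{proof}
Fix $T_0$ so that Lemma \ref{lem:apriori} applies with $\beta=\beta_0$ and $T_1=T_0$. Let $t_0$ be so large that $\{t\geq t_0\}$ lies in the future of this slice, and extend $f$ by zero. For given $T_2$ we solve Eqs.~\eqref{eq:linz} and \eqref{eq:final} with $\sigma_1,\sigma_2$ chosen so that $\alpha_1(T_0)=\alpha_2(T_0)=0$. This is possible in exactly one way: for $f=0$ the linear map $(\sigma_j)\mapsto(\alpha_j(T_0))$ is injective by Lemma \ref{lem:apriori}.

Apply that lemma with $\beta_0$ on $[T_0,T_2]$, and then with $\beta$ on $[T_1,T_2]$. Since $H^2\subset L^\infty$, we get $\|\eps\|_E\lesssim\lambda^\beta\|f\|_{k,\beta}$ uniformly in $T_2$. Thus $\lambda^{1-\beta}\eps$ is bounded in spacetime $L^2$. Let $Sf$ be the weak limit as $T_2\to\infty$ along a fixed ultrafilter. It depends linearly on $f$.

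Write $\eps=Sf$ and $P\eps=F:=f+5U^4\eps$. Since $\|U^4(t)\|_{C^i}\lesssim\lambda^{-i-2}$, we have $\lambda^{3-\beta}F\in L^2$. The Duhamel integral of $F$ from $t=\infty$ converges by the choice of $\beta_0$. It equals $\eps$, as one sees by expanding the difference in eigenfunctions of $-\Delta_g+h$. Hence
\[ \|\eps(t)\|_{H^{i+1}}+\|\partial_t\eps(t)\|_{H^i}\lesssim\int_t^\infty e^{C(t'-t)}\|F(t')\|_{H^i}\,dt', \]
with $C$ depending only on $h$. Use this for $i=0,\dots,k$. The $i$-th step loses at most $i+3$ powers of $\lambda$.
\end{proof}

\section{Construction of an exact solution}\label{sec:exact}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Given $k$, put $\beta=\beta_0+C_k+k+3$. By Proposition \ref{prop:app} choose a triple with $\|e\|_{k,2\beta}<\infty$. The finitely many steps and derivatives needed for this and for Proposition \ref{prop:S} determine $v_k$. The function $u=U+\eps$ solves Eq.~\eqref{eq:main} provided that
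\begin{equation}\label{eq:fix}
\eps=S\big(\mc N(\eps)-e\big),\qquad\mc N(\eps)=(U+\eps)^5-U^5-5U^4\eps .
\end{equation}
Since $H^k$ is an algebra, on the unit ball of $\|\cdot\|_{k,\beta}$ we have
\[ \|\mc N(\eps)-\mc N(\tilde\eps)\|_{k,2\beta-k-2}\lesssim\|\eps-\tilde\eps\|_{k,\beta}. \]
Moreover $2\beta-k-2-C_k\geq\beta+1$, and $\|\cdot\|_{k,\beta}\leq(\sup_{t\geq t_0}\lambda)\|\cdot\|_{k,\beta+1}$. For large $t_0$ the right-hand side of Eq.~\eqref{eq:fix} is therefore a contraction of this ball. Its fixed point satisfies $\|\eps\|_{H^k}+\|\partial_t\eps\|_{H^{k-1}}\lesssim\lambda^\beta$.

If $v=0$, use the triple which works for all orders. Eq.~\eqref{eq:fix} improves the exponent $\beta$ to $2\beta-k-2-C_k$. By iteration $\|\eps\|_{k,\beta}<\infty$ for all $\beta$, and then Proposition \ref{prop:S} gives the same for $k+1$. Thus $\eps$ is smooth and decays faster than any power of $\lambda$ in every Sobolev space.

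It remains to compute the norms of $U$. By Eq.~\eqref{eq:adm}, $|\nabla^iU|\lesssim q\rho^{-1-i}$. On a slice of constant $t$, the function $r$ is comparable to the minimum of $\ell$ and the distance to the two centers. Also $\lambda\ell^{-4}\to0$ by Eq.~\eqref{eq:tame}. Integration gives
\[ \|U\|_{H^i}\lesssim\lambda^{1-i}\ \ (1\leq i\leq k),\qquad\|\partial_tU\|_{L^2}\lesssim1,\qquad\|U\|_{L^2}+\|\partial_tU\|_{L^1}\to0 . \]
So $(u,\partial_tu)$ is bounded in $H^1\times L^2$ and tends weakly to zero, and $\|u\|_{H^s}\lesssim\lambda^{1-s}$ by interpolation. Conversely, $u\gtrsim\lambda^{-1/2}$ on a ball of radius comparable to $\lambda$. The embedding $H^s\subset L^{6/(3-2s)}$ gives $\|u\|_{H^s}\gtrsim\lambda^{1-s}$ for $1\leq s<\frac32$. Interpolating $H^{5/4}$ between $H^1$ and $H^s$ extends this to larger $s$. The second relation in Eq.~\eqref{eq:law} follows from Eq.~\eqref{eq:decay} and $\kappa\simeq1/d$. For $v=0$ we have $\lambda=ce^{-2\kappa t}$ by the choice of $\phi_0$.
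\end{proof}

\section{Choice of the geodesics}\label{sec:geo}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Fix $p_1$ and let $p_2$ approach it along a curve. By Lemma \ref{lem:spec} and the intermediate value theorem, $E(p_1,p_2)$ takes every sufficiently negative value $-\kappa^2$. Apply Theorem \ref{thm:geo} with $\mc K=\{(p_1,p_2)\}$ and translate in time.
\end{proof}

\subsection{The spectral condition}

\begin{lemma}\label{lem:neg}
If $h=0$ or $h=\frac18\mathrm{Scal}_g$, then $E(p_1,p_2)<0$ for all $p_1\neq p_2$.
\end{lemma}

\begin{proof}
Let $E_0$ be the lowest eigenvalue of $-\Delta_g+h$. Suppose first that $E_0\leq0$, which includes the case $h=0$. The corresponding positive eigenfunction has zero charges, so $E\leq E_0$ by Eq.~\eqref{eq:green}. If equality held, this function would be an eigenfunction of the static form and would vanish at $p_j$ by Eq.~\eqref{eq:E}. Hence $E<E_0$.

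Now let $h=\frac18\mathrm{Scal}_g$ and $E_0>0$. The Green's function $\mc G$ of $-\Delta_g+h$ is positive, and $4\pi\mc G(\cdot,p)=1/\dist(\cdot,p)+A(p)+o(1)$ at $p$. The positive mass theorem \cite{SY}, in the form used for the Yamabe problem \cite{LP}, states that $A(p)\geq0$. Apply Eq.~\eqref{eq:green} to $\phi=4\pi\mc G(\cdot,p_1)+4\pi\mc G(\cdot,p_2)$. We obtain
\[ \fa(\psi,\psi)=-4\pi\big(A(p_1)+A(p_2)+8\pi\mc G(p_1,p_2)\big)<0 . \qedhere \]
\end{proof}

\subsection{Near collisions}

\begin{lemma}\label{lem:coll}
Let $v>0$ and let $\epsilon:[0,\infty)\to(0,1]$ be decreasing. There are geodesics of speeds at most $v$ such that $d(t)>0$ for large $t$ and $d(t_n)\leq\epsilon(t_n)$ along a sequence $t_n\uparrow\infty$. If $M$ contains two geometrically distinct closed geodesics with a common point, one can achieve $d(t_n)\leq\epsilon(t_{n+1})$.
\end{lemma}

\begin{proof}
We begin with the second assertion. Let $\sigma_1,\sigma_2:\R/\Z\to M$ be the closed geodesics, with $\sigma_1(0)=\sigma_2(0)$ and lengths at most $\Lambda$. Put $v'=v/\Lambda$. Choose powers of two $Q_n\geq2$ inductively so that
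\[ Q_{n+1}\geq4Q_n^2,\qquad4\Lambda Q_{n+1}/Q_{n+2}\leq\epsilon(t_{n+1}),\qquad\text{where }t_n=(Q_1+\dots+Q_n)/v'. \]
Let $\theta=\sum_n1/Q_n$, $\delta_n=\sum_{i>n}Q_n/Q_i$ and $\theta_0=-\sum_n\delta_n$. Then $Q_n\theta\equiv\delta_n$ modulo $1$ and $0<\delta_n\leq2Q_n/Q_{n+1}\to0$. In particular $\theta\in(0,1)$ is irrational. Take
\[ x_1(t)=\sigma_1(v't),\qquad x_2(t)=\sigma_2(\theta_0+\theta v't). \]
At time $t_n$ the two parameters are $0$ and $-\sum_{i>n}\delta_i$ modulo $1$. So $d(t_n)\leq4\Lambda Q_{n+1}/Q_{n+2}\leq\epsilon(t_{n+1})$. Only finitely many pairs of parameters correspond to intersections of $\sigma_1$ and $\sigma_2$. As $\theta$ is irrational, each pair occurs at most once. Thus $d>0$ for large $t$.

For the first assertion, recall that almost every unit tangent vector is forward recurrent under the geodesic flow, by Poincar\'e's theorem. If all recurrent vectors are periodic, then some point has infinitely many periodic directions, and the case just treated applies. Otherwise there is a recurrent, nonperiodic geodesic $x_1$ of speed $v$. Two compact arcs of $x_1$ with disjoint parameter intervals have only finitely many common points. Indeed, otherwise $\dot x_1(t)=\pm\dot x_1(t')$ for some $t\neq t'$. The plus sign would make $x_1$ periodic, and the minus sign would force $\dot x_1((t+t')/2)=0$.

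We construct nested closed balls $D_n$ of positive radius at most $\epsilon(t_n)$, centered at points $x_1(t_n)$, and disjoint from $x_1([0,n])$. Start with $D_0=M$. Given $D_n$, recurrence provides an arbitrarily late interval $I$ with $x_1(I)$ in the interior of $D_n$. By the preceding remark there is $t_{n+1}\in I$ with $x_1(t_{n+1})\notin x_1([0,n+1])$. Let $D_{n+1}$ be a small ball around this point. Finally let $x_2$ be constant, equal to a point of $\bigcap_nD_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fast}]
We may assume that $\Theta(t)\to\infty$. Let $h=0$ or $h=\frac18\mathrm{Scal}_g$. By Lemma \ref{lem:neg}, Theorem \ref{thm:geo} applies with $\mc K=M\times M$. Use it for the geodesics of Lemma \ref{lem:coll}, with $\epsilon=e^{-\Theta}$ and $v\leq v_k$. Since $|d'|\leq2v$,
\[ \int_{t_0}^t\frac{dt'}{d(t')}\geq\frac1{2v}\log\frac{d(t_0)}{\min_{[t_0,t]}d}. \]
The constants in the second relation of Eq.~\eqref{eq:law} do not depend on $v$. If $v$ is small enough, we therefore have $\lambda(t)\lesssim\min_{[t_0,t]}d$ for large $t$. It follows that
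\[ \|u(t)\|_{H^s}\gtrsim e^{(s-1)\Theta(t)} \]
at the times $t=t_n$. Under the hypothesis on closed geodesics this holds for all $t\in[t_n,t_{n+1}]$ with $n$ large, and hence for all large $t$. As $\Theta$ is increasing, the translate $u(t_0+\cdot)$ has the required properties.

Finally, let $M=\R^3/\Gamma$ be a flat torus and $h$ a constant. For $h=0$, Lemmas \ref{lem:spec} and \ref{lem:neg} give $E\leq-c<0$ uniformly. By scaling, on the torus $\R^3/(n^{-1}\Gamma)$ with the constant potential $h$ we have $E\leq h-cn^2$, which is negative for a large integer $n$. The preceding argument applies on this smaller torus, and the solution lifts to its finite cover $M$.
\end{proof}

\end{document}
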